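\documentclass[12pt,reqno]{amsart}

\usepackage{hyperref}
\usepackage[letterpaper]{geometry}
\usepackage{amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Chaotic Motion of Two Monopoles]{Chaotic and Closed Geodesics on the Moduli Space of Two Monopoles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the geodesic flow of the Atiyah--Hitchin metric, which governs the slow motion of two monopoles. For every large angular momentum, we prove that the flow has a horseshoe with infinitely many symbols. In particular it has positive topological entropy, and there are captured and oscillatory geodesics. We also prove that the number of closed geodesics, counted up to rotations, grows at least exponentially with the length.
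\end{abstract}

\maketitle

\section{Introduction}
Slowly moving $\mathrm{SU}(2)$-monopoles on $\mathbb{R}^3$ approximately follow geodesics of the hyperk\"ahler metric on their moduli space. This was proposed by Manton \cite{Manton} and justified by Stuart \cite{Stuart}. The first nontrivial case is the moduli space $\mathcal{M}$ of centered monopoles of charge two, a complete four-manifold with an isometric action of $\mathrm{SO}(3)$. Its metric was found by Atiyah and Hitchin \cite{AH}. Near infinity it is exponentially close to a Taub--NUT metric of negative mass. Gibbons and Manton \cite{GM} showed that the geodesic flow of this model is integrable: the relative electric charge of the monopoles is conserved, and they move on conics. In the true metric the monopoles can exchange electric charge.

Whether the resulting motion is regular or chaotic has been discussed since the 1980s. Wojtkowski \cite{Woj} used KAM theory to construct bounded quasiperiodic geodesics, and Bates and Montgomery \cite{BM} found closed geodesics along which the monopoles rotate rigidly. In the other direction, the numerical experiments of Temple-Raston and Alexander \cite{TRA} and of Fariello, Forkel and Krein \cite{FFK} indicate chaos. Valent and Ben Yahia \cite{VB} single out the integrability of this flow as the main problem left by their study of hyperk\"ahler Bianchi metrics. We are not aware of a published proof that the flow is chaotic.

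In this paper we give such a proof. Away from the axially symmetric monopoles, a point of $\mathcal{M}$ is described by a radial coordinate $s$, which is asymptotically the separation of the monopoles, and by three Euler angles. One of these angles, $\psi$, is conjugate to the relative electric charge $Q$. We denote by $J$ the length of the conserved angular momentum, and by $\ell$ the arc length. The normalizations are fixed in Section \ref{Prelim_sec}.

\begin{theorem}\label{Main_thm}
There is $J_0$ such that for every $J\geqslant J_0$ there is an integer $m_0$ with the following property. Let $I\subset\mathbb{Z}$ be a nonempty interval, finite or infinite, and choose an integer $m_n\geqslant m_0$ whenever $n,n+1\in I$. Then $\mathcal{M}$ has a complete unit speed geodesic of angular momentum $J$ along which the local minima of $s$ occur exactly at increasing times $\ell_n$, $n\in I$, and
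\[|s(\ell_n)-J^2/2|<1,\qquad |\psi(\ell_{n+1})-\psi(\ell_n)-\pi m_n|<1,\]
\[m_n^{2/3}<\max_{[\ell_n,\ell_{n+1}]}s<3m_n^{2/3}.\]
If $I$ is bounded above (resp.\ below), then $s\to\infty$ as $\ell\to+\infty$ (resp.\ $-\infty$), and the limit of $\dd s/\dd\ell$ can be chosen to be zero or to be nonzero. Moreover, the geodesic flow has a compact invariant set, with angular momentum $J$, on which its topological entropy is positive.
\end{theorem}

Thus two monopoles arriving from infinity can pass each other any prescribed number of times before separating, or can be captured forever. The past and the future of a geodesic can be chosen independently from the four types below, which are Chazy's final motions of celestial mechanics.

\renewcommand{\arraystretch}{1.3}
\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|}
\hline
Type& Behavior as $\ell\to+\infty$& Symbols\\
\hline
hyperbolic& $s\to\infty$, $\lim \dd s/\dd\ell>0$& $I$ bounded above\\
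parabolic& $s\to\infty$, $\lim \dd s/\dd\ell=0$& $I$ bounded above\\
bounded& $\limsup s<\infty$& $m_n$ bounded as $n\to\infty$\\
oscillatory& $\liminf s<\infty=\limsup s$& $m_n$ unbounded as $n\to\infty$\\
\hline
\end{tabular}
\vspace{0.5em}
\caption{Final motions}
\end{table}

Periodic symbol sequences give geodesics which close up only after a rotation. By varying $J$ we can make this rotation trivial, and we obtain the following result.

\begin{theorem}\label{Closed_thm}
There is $c>0$ such that, for all large $R$, the manifold $\mathcal{M}$ has at least $\e^{cR}$ closed geodesics of length at most $R$, no two of which have images related by an element of $\mathrm{SO}(3)$. They all lie in one compact subset of $\mathcal{M}$.
\end{theorem}

Bielawski \cite{Bie} proved that for every $k\geqslant2$ the moduli space of strongly centered monopoles of charge $k$ contains a totally geodesic submanifold homothetic to $\mathcal{M}$ or to its double cover (see also \cite{HS} for $k=3$). Hence Theorem \ref{Main_thm} gives a compact invariant set of positive entropy in every charge $k\geqslant 2$.

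The outline of the proof is that of Moser's treatment of the Sitnikov problem \cite{Moser}:
\begin{itemize}
\item Describe the two families of orbits which are parabolic in the past and in the future.
\item Show that they intersect transversally.
\item Join passages near such an intersection by long elliptic excursions.
\end{itemize}
The difficulty lies in the second step. The metric contains no small parameter, and for large $J$ the distance between the two families is about $\e^{-J^3/3}$. This is far smaller than any power of the perturbation, whose size is about $\e^{-J^2/2}$. The same phenomenon occurs in the restricted three-body problem, where it was handled by Guardia, Mart\'in and Seara \cite{GMS}. As usual for exponentially small splitting, we pass to complex time. A special feature of our problem is that the perturbation decays exponentially in $s$. The Melnikov integral is then an Airy integral, and at its saddle point the perturbation is still of size $\e^{-J}$. So first order perturbation theory is valid on a suitable contour, and we never have to approach a singularity. For the first step we use wave operators, constructed by Cook's method from scattering theory \cite{RS}. For the third we use a contraction on a space of sequences, as in the anti-integrable limit of Aubry and Abramovici \cite{AA}.

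Section \ref{Prelim_sec} writes the geodesic equations as a perturbation of a polynomial vector field, and Section \ref{Comp_sec} compares the two flows. The splitting is computed in Section \ref{Split_sec}. Theorem \ref{Main_thm} is proved in Section \ref{Glue_sec}, and Theorem \ref{Closed_thm} in Section \ref{Closed_sec}.

\section{Preliminaries}\label{Prelim_sec}
Throughout, $J$ is large. In Sections \ref{Prelim_sec}--\ref{Split_sec}, the letters $c,C$ denote positive constants independent of $J$, which may change from line to line, and $o(1)$ refers to $J\to\infty$.

\subsection{The metric}
The complement of the axially symmetric monopoles in $\mathcal{M}$ is $(0,\infty)\times\mathrm{SO}(3)/V$, where $V$ is the group of diagonal matrices. We work on the cover $(0,\infty)\times\mathrm{SO}(3)$. In terms of the standard invariant one-forms $\sigma_j$, the metric is \cite{AH,GM}
\[g=\frac{b^2}{r^2}\,\dd r^2+a^2\sigma_1^2+b^2\sigma_2^2+c^2\sigma_3^2,\qquad r=2K,\]
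where, for this formula only, $a,b,c$ are the functions determined by
\[w_1:=bc=-4KE,\quad w_2:=ca=-4K(E-k'^2K),\quad w_3:=ab=4K(K-E).\]
Here $K,E$ are the complete elliptic integrals of modulus $k\in(0,1)$, and a prime refers to the complementary modulus.

Put $s=\pi K/K'$, and let $\theta_2,\theta_3,\theta_4$ be the Jacobi theta constants with nome $\e^{-s}$. Then $\theta_3^2=2K'/\pi$, and $-\pi^2\partial_s\log\theta_j$ equals $K'E'$, $K'(E'-k^2K')$, $K'(E'-K')$ for $j=2,3,4$ respectively. By Legendre's relation,
\begin{equation}\label{Theta_eq}
(w_1,w_2,w_3)=-2s(1,1,1)-4s^2\partial_s(\log\theta_4,\log\theta_3,\log\theta_2).
\end{equation}
Since $r=s\theta_3^2$, we have $\dd r/r=-w_2\,\dd s/(2s^2)$, and therefore
\begin{equation}\label{Metric_eq}
g=w_1w_2w_3\left(\frac{\dd s^2}{4s^4}+\frac{\sigma_1^2}{w_1^2}+\frac{\sigma_2^2}{w_2^2}+\frac{\sigma_3^2}{w_3^2}\right).
\end{equation}

\subsection{The geodesic equations}
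Let $p$ be the momentum conjugate to $s$, and let $M_j$ be the momenta dual to $\sigma_j$. The Hamiltonian $H$ of the geodesic flow is given by
\[2H=\frac{4s^4p^2+\sum_j w_j^2M_j^2}{w_1w_2w_3}.\]
We use the Andoyer variables of rigid body dynamics \cite{AKN}. Rotate the geodesic so that its angular momentum points along the third axis in space, and let $(\chi,\vartheta,\psi)$ be the Euler angles. With a suitable origin for $\psi$,
\[M_1^2=(J^2-Q^2)\cos^2\psi,\quad M_2^2=(J^2-Q^2)\sin^2\psi,\quad M_3=Q=J\cos\vartheta.\]
For $|Q|<J$, the geodesic equations are Hamilton's equations for $H$ and
\[\varpi=\dd p\wedge\dd s+\dd Q\wedge\dd\psi+\dd J\wedge\dd\chi.\]
The group $V$ acts on $(\psi,Q)$ through $(\psi,Q)\mapsto(\psi+\pi,Q)$ and $(\psi,Q)\mapsto(-\psi,-Q)$.

Define a new time $\tau$ and a new Hamiltonian $\mathcal{K}$ by
\[\frac{\dd\ell}{\dd\tau}=\frac{w_1w_2w_3}{4s^3},\qquad \mathcal{K}=\frac{w_1w_2w_3}{4s^3}\Big(H-\frac12\Big).\]
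Unit speed geodesics become the orbits of $\mathcal{K}$ on the level $\mathcal{K}=0$. We write
\[\beta=\beta(Q)=(Q^2-4)/4,\qquad \mu=\mu(Q)=1+2\beta.\]

\begin{lemma}\label{Expansion_lem}
We have $\dd\ell/\dd\tau=s-2+O(s^3\e^{-2s})$ as $s\to\infty$, and
\[2\mathcal{K}=sp^2+J^2/s+\beta s-2\mu+2W,\]
where
\begin{equation}\label{W_eq}
W=4(J^2-Q^2)\e^{-s}\cos2\psi+(J^2-Q^2)(\epsilon_1+\epsilon_2\cos2\psi)+Q^2\epsilon_3+\epsilon_4.
\end{equation}
The functions $\epsilon_j(s)$ are holomorphic for $\Re s>0$. For $\Re s\geqslant2$ they and their derivatives are $O(|s|^3\e^{-2\Re s})$.
\end{lemma}
\begin{proof}
The theta constants are holomorphic and nonzero for $\Re s>0$. For $\Re s\geqslant 1$, their product expansions and \eqref{Theta_eq} give
\begin{align*}
w_1&=-2s\big(1+4s\e^{-s}+O(|s\e^{-2s}|)\big),\\
w_2&=-2s\big(1-4s\e^{-s}+O(|s\e^{-2s}|)\big),\\
w_3&=s(s-2)+O(|s^2\e^{-2s}|).
\end{align*}
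Substitute these into $2\mathcal{K}=sp^2+\big(\sum_jw_j^2M_j^2-w_1w_2w_3\big)/(4s^3)$. The derivatives are bounded by Cauchy's estimates.
\end{proof}

Put $y=sp$ and $z=(s,y,\psi,Q)$, and from now on let a prime denote $\dd/\dd\tau$ along orbits. On $\mathcal{K}=0$, Hamilton's equations become $z'=X_0(z)+X_1(z)$, where
\begin{equation}\label{System_eq}
\begin{aligned}
X_0&=\big(y,\ \mu-\beta s,\ Q(s/4-1),\ 0\big),\\
X_1&=\big(0,\ -\partial_s(sW),\ \partial_QW,\ -\partial_\psi W\big),
\end{aligned}
\end{equation}
together with
\begin{equation}\label{Chi_eq}
\chi'=J/s+\partial_JW.
\end{equation}
We consider $X=X_0+X_1$ also off the level $\mathcal{K}=0$. Differentiation shows that it preserves
\[\mathcal{E}:=2s\mathcal{K}=\mathcal{E}_0+2sW,\qquad \mathcal{E}_0=y^2+J^2+\beta s^2-2\mu s,\]
and that $X_0$ preserves $\mathcal{E}_0$. Every orbit of $X$ with $\mathcal{E}=0$ and $|Q|<J$ gives a unit speed geodesic. We take $\psi\in\mathbb{R}$. Both vector fields are invariant under $\psi\mapsto\psi+\pi$, and both are reversed by
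\[\mathcal{R}(s,y,\psi,Q)=(s,-y,-\psi,Q).\]

\subsection{The model flow}\label{Model_subsec}
The flow $\Phi_\tau$ of $X_0$ describes the Taub--NUT geodesics. Set
\[S_1(\tau)=\frac{\sin(\sqrt\beta\,\tau)}{\sqrt\beta},\quad S_2(\tau)=\frac{1-\cos(\sqrt\beta\,\tau)}{\beta},\quad S_3(\tau)=\frac{\tau-S_1(\tau)}{\beta}.\]
Each $S_j$ is $\tau^j$ times an entire function of $\beta\tau^2$. The orbit of $\zeta=(s,y,\psi,Q)$ has constant $Q$, and
\begin{equation}\label{Model_eq}
\begin{aligned}
s(\tau)&=s+yS_1+(\mu-\beta s)S_2,\qquad y(\tau)=s'(\tau),\\
\psi(\tau)&=\psi+Q(s/4-1)\tau+Q\big(yS_2+(\mu-\beta s)S_3\big)/4.
\end{aligned}
\end{equation}
In particular, the point $\zeta_\phi=(J^2/2,0,\phi,2)$ has $\mathcal{E}_0=0$, and its orbit is the \emph{parabola}
\begin{equation}\label{Parabola_eq}
\Phi_\tau(\zeta_\phi)=\big(s_0(\tau),\tau,\phi+\Psi(\tau),2\big),
\end{equation}
where
\[s_0(\tau)=\frac{J^2+\tau^2}{2},\qquad \Psi(\tau)=\Big(\frac{J^2}{4}-2\Big)\tau+\frac{\tau^3}{12}.\]

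Let $\mathcal{N}$ be the set of real points with $|s-J^2/2|,|y|,|Q-2|<J^{-12}$, and let $\frac12\mathcal{N}$ be defined in the same way with $J^{-12}/2$. For $\zeta\in\mathcal{N}$ there is a unique time $t(\zeta)=O(J^{-12})$ at which the model orbit has $y=0$. Let $\phi(\zeta)$ be the value of $\psi$ at that time. The functions $t,\phi$ are smooth, and their derivatives of any fixed order are $O(J^C)$.

\begin{lemma}\label{Model_lem}
Let $\zeta\in\mathcal{N}$ and $\tau\in\mathbb{R}$.
\begin{enumerate}[label=(\roman*)]
\item If $|\beta|\tau^2\leqslant30$, then $s(\tau)\geqslant J^2/2-1+c\tau^2$. In this range $s(\tau)$, $D\Phi_\tau$, $(D\Phi_\tau)^{-1}$ and their derivatives of any fixed order are $O((J+|\tau|)^C)$.
\item $y(\tau)=\lambda S_1(\tau-t(\zeta))$, where $\lambda=\lambda(\zeta)=1+o(1)$.
\item If $\beta>0$, then at time $t(\zeta)+\pi/\sqrt\beta$ we have $y=0$, $s=(2+o(1))/\beta$ and $\psi=\phi(\zeta)+\Theta(Q)/2$, where
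\begin{equation}\label{Twist_eq}
\Theta(Q)=\pi\beta^{-3/2}(1-2\beta)\sqrt{1+\beta}.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Since $30<4\pi^2$, in the range of (i) we have $S_2\geqslant c\tau^2$ and $|S_1|\leqslant C|\tau|$. Also $\mu-\beta s=1+o(1)$ on $\mathcal{N}$. So (i) follows from \eqref{Model_eq} and $(D\Phi_\tau)^{-1}=D\Phi_{-\tau}\circ\Phi_\tau$. For (ii) and (iii), apply \eqref{Model_eq} to the initial point $\Phi_{t(\zeta)}(\zeta)$. During the time $\pi/\sqrt\beta$ the angle $\psi$ increases by $Q(\mu/(4\beta)-1)\pi/\sqrt\beta$, and $Q=2\sqrt{1+\beta}$.
\end{proof}

\section{Comparison with the Model Flow}\label{Comp_sec}
\subsection{Variation of constants}
A curve $z(\tau)=\Phi_\tau(\zeta(\tau))$ is an orbit of $X$ if and only if
\begin{equation}\label{Interaction_eq}
\zeta'=Y(\tau,\zeta):=(D\Phi_\tau(\zeta))^{-1}X_1(\Phi_\tau(\zeta)).
\end{equation}
Elliptic orbits come back, so solutions of this equation need not converge as $\tau\to\infty$. To isolate a single passage, fix a smooth function $\kappa$ which equals $1$ on $[-20,20]$ and is supported in $[-30,30]$, and consider
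\begin{equation}\label{Cutoff_eq}
\zeta'=\kappa(\beta\tau^2)\,Y(\tau,\zeta),
\end{equation}
where $\beta$ is evaluated at $\zeta$.

\begin{lemma}\label{Wave_lem}
Let $\tau_0$ be $0$ or $-\infty$. For every prescribed value $\zeta(\tau_0)\in\frac12\mathcal{N}$, equation \eqref{Cutoff_eq} has a unique solution $\zeta:[-\infty,\infty]\to\mathcal{N}$. It depends smoothly on $\zeta(\tau_0)$ and $J$, and
\begin{align*}
\zeta(\tau)-\zeta(\tau_0)&=O(\e^{-J^2/3}),\\
\zeta(\tau)-\zeta(\pm\infty)&=O(\e^{-J^2/3-c\tau^2})\quad\text{for }\pm\tau\geqslant0.
\end{align*}
The same bounds hold for the derivatives of these differences, of any fixed order, with respect to $\tau$, $\zeta(\tau_0)$ and $J$.
\end{lemma}
\begin{proof}
By Lemmas \ref{Expansion_lem} and \ref{Model_lem}(i), the right hand side of \eqref{Cutoff_eq} and its derivatives of any fixed order are $O(\e^{-J^2/3-c\tau^2})$ on $\mathbb{R}\times\mathcal{N}$. This bound has a small integral over $\mathbb{R}$, so the integral equation based at $\tau_0$ is solved by contraction. The estimates follow from that equation and its derivatives.
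\end{proof}

\subsection{Outgoing and incoming data}
\begin{definition}
The \emph{pericenter section} is
\[\Sigma=\{\,y=0,\ \mathcal{E}=0,\ |Q-2|<J^{-17},\ |s-J^2/2|<1\,\}.\]
\end{definition}
In this region $\partial_s\mathcal{E}=-2+o(1)$. Hence $(\psi,Q)$ are coordinates on $\Sigma$, and $s=J^2/2+O(J^{-13})$ is a smooth function of $(\psi,Q,J)$ whose derivatives are $O(J^C)$. In particular $\Sigma\subset\frac12\mathcal{N}$.

\begin{proposition}\label{Data_prop}
There is a map $F=(\phi^+,Q^+):\Sigma\to\mathbb{R}^2$, of class $C^2$ jointly with $J$, such that $F-(\psi,Q)$ is $\pi$-periodic in $\psi$ and is $O(\e^{-J^2/4})$ in $C^2$. The orbit $z(\tau)$ of $X$ starting at $z\in\Sigma$ behaves as follows.
\begin{enumerate}[label=(\roman*)]
\item If $Q^+(z)>2$, then $y>0$ on an interval $(0,\tau_*)$, where $\tau_*\geqslant3\beta(Q^+)^{-1/2}$ depends continuously on $(z,J)$. At time $\tau_*$,
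\[y=0,\quad Q=Q^+,\quad \psi=\phi^++\Theta(Q^+)/2,\quad s=(2+o(1))/\beta(Q^+).\]
\item If $Q^+(z)=2$, then $y>0$ for all $\tau>0$, $s\to\infty$ and $\dd s/\dd\ell\to0$. We put $\tau_*=\infty$.
\item If $Q^+(z)<2$, then $y>0$ for all $\tau>0$, $s\to\infty$, and $\dd s/\dd\ell$ has a positive limit.
\end{enumerate}
In cases (i) and (ii), $s\geqslant c(1+\tau^2)$ on $[0,\tau_*)$. In all cases, for $J^2/2\leqslant\tau\leqslant2J^2$,
\begin{equation}\label{FiniteTime_eq}
Q^+(z)-Q(z(\tau))=O(\e^{-cJ^4})\quad\text{in }C^1\text{ with respect to }(z,\tau).
\end{equation}
\end{proposition}
\begin{proof}
Let $\zeta(\tau)$ solve \eqref{Cutoff_eq} with $\zeta(0)=z$. Write $\beta_\tau$ for the value of $\beta$ at $\zeta(\tau)$. By Lemma \ref{Wave_lem}, $|\beta_\infty|\leqslant2J^{-17}$, and $|\beta_\tau-\beta_\infty|\tau^2=o(1)$ uniformly in $\tau\geqslant0$. So the cutoff equals $1$, and $z(\tau)=\Phi_\tau(\zeta(\tau))$, as long as $|\beta_\infty|\tau^2\leqslant16$. In this range the lower bound for $s$ follows from Lemma \ref{Model_lem}(i).

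The function $\bar\tau=\tau-t(\zeta(\tau))$ vanishes at $0$ and has derivative $1+o(1)$. By Lemma \ref{Model_lem}(ii), $y>0$ for $\tau>0$ as long as $\beta_\tau\bar\tau^2<\pi^2$. If $\beta_\infty\leqslant0$, this holds in the whole range above. If $\beta_\infty>0$, it holds for $\tau\leqslant3\beta_\infty^{-1/2}$.

Suppose $\beta_\infty>0$. For $3\leqslant\tau\sqrt{\beta_\infty}\leqslant4$, the difference $\zeta(\tau)-\zeta(\infty)$ and its derivatives are $O(\e^{-J^2/3-c/\beta_\infty})$. Hence the equation $\sqrt{\beta_\tau}\,\bar\tau=\pi$ has a unique solution $\tau_*$ in this interval. It is smooth in $(z,J)$, and its derivatives of order at most two are $O(J^C\beta_\infty^{-C})$. Define
\[F_\infty(z)=(\phi,Q)(\zeta(\infty)),\qquad
F(z)=\begin{cases}(\phi,Q)(\zeta(\tau_*))&\text{if }\beta_\infty>0,\\ F_\infty(z)&\text{if }\beta_\infty\leqslant0.\end{cases}\]
On $\{\beta_\infty>0\}$, the difference $F-F_\infty$ and its derivatives of order at most two are
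\begin{equation}\label{Flat_eq}
O\big(J^C\beta_\infty^{-C}\e^{-J^2/3-c/\beta_\infty}\big).
\end{equation}
Thus $F$ is $C^2$, and $Q^+-2$ has the sign of $\beta_\infty$. Since $\phi(z)=\psi$ on $\Sigma$, Lemma \ref{Wave_lem} and \eqref{Flat_eq} give the estimate for $F-(\psi,Q)$. They also give \eqref{FiniteTime_eq}, because $Q(z(\tau))=Q(\zeta(\tau))$. Statement (i) is Lemma \ref{Model_lem}(iii) applied to $\zeta(\tau_*)$.

Along an orbit with $\mathcal{E}=0$ on which $s\to\infty$ and $Q$ converges, $(y/s)^2$ tends to $-\lim\beta$. By Lemma \ref{Expansion_lem}, so does $(\dd s/\dd\ell)^2$. This proves (ii).

Finally, suppose $\beta_\infty<0$. At the time $\tau_1=|\beta_\infty|^{-1/2}\geqslant J^8$ we have $s\geqslant c\tau_1^2$, $y>0$ and $\beta=(1+o(1))\beta_\infty$. From then on, as long as $2\beta_\infty<\beta<\beta_\infty/2$ along $z(\tau)$, equation \eqref{System_eq} gives $y'\geqslant1/2$, and so $s\geqslant c\tau_1^2+(\tau-\tau_1)^2/4$. During that time the total variation of $Q$ is $O(J^2\e^{-c\tau_1^2})=o(|\beta_\infty|)$. So these inequalities persist forever, and $\beta$ has a negative limit. This proves (iii).
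\end{proof}

By reversibility, the backward orbit is described in the same way by
\[\phi^-(\psi,Q)=-\phi^+(-\psi,Q),\qquad Q^-(\psi,Q)=Q^+(-\psi,Q).\]
The set $\{Q^+=2\}$ is a graph $Q=q(\psi)=q(\psi,J)$, where $q$ is $C^2$ and $\pi$-periodic in $\psi$. The set $\{Q^-=2\}$ is the graph $Q=q(-\psi)$. These curves consist of the points whose orbits are parabolic in the future and in the past, respectively.

\begin{lemma}\label{Match_lem}
Let $z,\tilde z\in\Sigma$ satisfy
\[Q^+(z)=Q^-(\tilde z)=x>2,\qquad \phi^-(\tilde z)-\phi^+(z)=\Theta(x).\]
Then $\tilde z$ is the next point of $\Sigma$ on the orbit of $z$. Between them, $s$ increases strictly to the value $(2+o(1))/\beta(x)$ and then decreases strictly.
\end{lemma}
\begin{proof}
By Proposition \ref{Data_prop}(i), the forward orbit of $z$ and the backward orbit of $\tilde z$ reach points with $y=0$, $\mathcal{E}=0$, $Q=x$ and $s>\mu/\beta$. The values of $\psi$ there are $\phi^+(z)+\Theta(x)/2$ and $\phi^-(\tilde z)-\Theta(x)/2$, which agree. For these values of $y,\psi,Q$, the function $\mathcal{E}$ is negative at $s=\mu/\beta$. It is convex for $s\geqslant\mu/\beta$, since $\partial_s^2\mathcal{E}=2\beta+O(J^2\e^{-s/2})$. Hence it has only one zero there, and the two points coincide.
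\end{proof}

\section{Splitting of the Parabolic Orbits}\label{Split_sec}
We now measure the distance between the two parabolic curves. To leading order it is the electric charge exchanged by two monopoles which arrive on a parabolic orbit.

\begin{theorem}\label{Split_thm}
As $J\to\infty$,
\[q(-\psi)-q(\psi)=A_J\big(\sin2\psi+O(\e^{-J/2})\big)\]
in $C^1$ with respect to $\psi$, where
\begin{equation}\label{Airy_eq}
\begin{aligned}
A_J&=2^{13/3}\pi\,\e^{-11/3}(J^2-4)\,\mathrm{Ai}\big(2^{-2/3}(J^2-7)\big)\\
&\sim8\sqrt{2\pi}\,\e^{-11/3}J^{3/2}\e^{-J^3/3+7J/2}.
\end{aligned}
\end{equation}
\end{theorem}

\subsection{The first order term}
By \eqref{W_eq}, the leading term of $Q'=-\partial_\psi W$ along the parabola \eqref{Parabola_eq} is
\[f(\tau,\phi)=8(J^2-4)\e^{-s_0(\tau)}\sin\big(2\phi+2\Psi(\tau)\big).\]

\begin{lemma}\label{Melnikov_lem}
For every $\phi\in\mathbb{C}$ we have $\int_{\mathbb{R}}f(\tau,\phi)\,\dd\tau=A_J\sin2\phi$.
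\end{lemma}
\begin{proof}
Since $s_0$ is even and $\Psi$ is odd, the integral is $8(J^2-4)\sin2\phi\int_{\mathbb{R}}\e^{-s_0+2\ii\Psi}\,\dd\tau$. With $\tau=2^{1/3}\xi-\ii$,
\[-s_0+2\ii\Psi=\ii\Big(\frac{\xi^3}{3}+2^{-2/3}(J^2-7)\xi\Big)-\frac{11}{3}.\]
Now use $2\pi\mathrm{Ai}(u)=\int\e^{\ii(\xi^3/3+u\xi)}\,\dd\xi$, where the integral is over any horizontal line in the upper half plane.
\end{proof}
The second line of \eqref{Airy_eq} follows from $\mathrm{Ai}(u)\sim\e^{-2u^{3/2}/3}/(2\sqrt\pi\,u^{1/4})$ as $u\to+\infty$.

\subsection{Complex time}
Put $L=J^2$. For real $\phi$, solve \eqref{Interaction_eq} on $[-L,L]$ with $\zeta(-L)=\zeta_\phi$, and set
\[D_L(\phi)=Q(\zeta(L))-2.\]
On this interval \eqref{Interaction_eq} and \eqref{Cutoff_eq} agree, since $|\beta|L^2=O(J^{-8})$ on $\mathcal{N}$. Let
\[T=\Im\Psi\big(\ii(J-1)\big)=\frac{J^3}{6}-\frac{9J}{4}+\frac{25}{12}.\]
The point $\ii(J-1)$ is close to the saddle point of the integral in Lemma \ref{Melnikov_lem}. Accordingly, \eqref{Airy_eq} gives
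\begin{equation}\label{Size_eq}
\e^{-J-2T}\leqslant CA_J.
\end{equation}

\begin{proposition}\label{Strip_prop}
The function $D_L$ extends to a $\pi$-periodic holomorphic function on the strip $|\Im\phi|\leqslant T$, and there
\[|D_L(\phi)-A_J\sin2\phi|\leqslant J^C\e^{-2J}.\]
\end{proposition}
\begin{proof}
We first choose a path on which the angle $\phi+\Psi$ is real. Write $\tau=u+\ii v$. For $|v|\leqslant J-1$,
\begin{equation}\label{ReS_eq}
\Re s_0=\frac{J^2+u^2-v^2}{2}\geqslant J-\frac12+\frac{u^2}{2},\qquad \partial_v\Im\Psi=\frac{J^2-8+u^2-v^2}{4}>0.
\end{equation}
The function $\Im\Psi$ is odd in $v$, and at $v=J-1$ it equals $T+u^2v/4\geqslant T$. Hence for $|h|\leqslant T$ the equation $\Im\Psi=h$ has a unique solution $v=v_h(u)\in[-J+1,J-1]$. It is continuous in $(h,u)$, and $|\partial_uv_h|\leqslant CJ$. Let $\Gamma_h$ be the simple path from $-L$ to $L$ formed by the graph of $v_h$ over $[-L,L]$ and two vertical segments at its ends. It lies in $|\tau|\leqslant2J^2$, its length is $O(J^3)$, and $\Gamma_0=[-L,L]$.

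Let $\Im\phi=-h$, let $\tau\in\Gamma_h$, and let $\zeta\in\mathbb{C}^4$ satisfy $|\zeta-\zeta_\phi|\leqslant J^{-12}$. Then $|\beta\tau^2|=O(J^{-8})$, so \eqref{Model_eq} gives $D\Phi_\tau=O(J^{10})$ and $(D\Phi_\tau)^{-1}=O(J^C)$. In particular $\Phi_\tau(\zeta)$ is within distance $1$ of $\Phi_\tau(\zeta_\phi)$. By \eqref{ReS_eq}, the coordinates of $\Phi_\tau(\zeta)$ satisfy
\begin{align*}
\Re s&\geqslant J-2,& |\Im\psi|&\leqslant1&&\text{on the graph},\\
\Re s&\geqslant J^4/2,& |\Im\psi|&\leqslant T+1&&\text{on the vertical segments}.
\end{align*}
Also $|s|=O(J^4)$ and $T=O(J^3)$. By Lemma \ref{Expansion_lem}, $Y$ is holomorphic at these points and $|Y|\leqslant J^C\e^{-J}$. By Cauchy's estimates, $|D_\zeta Y|\leqslant J^C\e^{-J}$ for $|\zeta-\zeta_\phi|\leqslant J^{-12}/2$. Since $\Phi_\tau$ preserves $Q$, the $Q$-component $Y_Q$ of $Y$ is $-(\partial_\psi W)\circ\Phi_\tau$. So \eqref{W_eq} also gives
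\[|Y_Q(\tau,\zeta_\phi)-f(\tau,\phi)|\leqslant J^C\e^{-2J}\quad\text{on }\Gamma_h.\]

It follows that the solution of \eqref{Interaction_eq} with $\zeta(-L)=\zeta_\phi$ exists along all of $\Gamma_h$, that $|\zeta-\zeta_\phi|\leqslant J^C\e^{-J}$, and that
\begin{equation}\label{FirstOrder_eq}
Q(\zeta(L))-2=\int_{\Gamma_h}f(\tau,\phi)\,\dd\tau+O(J^C\e^{-2J}).
\end{equation}
This solution extends holomorphically in both variables to a neighborhood of $\Gamma_h\times\{\phi\}$, and that neighborhood contains the paths belonging to nearby values of $\phi$. So the left hand side of \eqref{FirstOrder_eq} is holomorphic in $\phi$. It is $\pi$-periodic, and it equals $D_L$ for real $\phi$.

As $f$ is entire in $\tau$, we may replace $\Gamma_h$ by $[-L,L]$ in the integral. The integral of $|f|$ over $\mathbb{R}\setminus[-L,L]$ is $O(J^2\e^{2T-J^4/2})$. Lemma \ref{Melnikov_lem} finishes the proof.
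\end{proof}

\subsection{Back to real orbits}
\begin{proof}[Proof of Theorem \ref{Split_thm}]
By Proposition \ref{Strip_prop}, the coefficient of $\e^{2\ii k\phi}$ in the Fourier series of $D_L-A_J\sin2\phi$ is at most $J^C\e^{-2J-2|k|T}$. Differentiation removes the constant term. So by \eqref{Size_eq}, for real $\phi$,
\begin{equation}\label{Derivative_eq}
\partial_\phi D_L=2A_J\cos2\phi+O(J^C\e^{-2J-2T})=2A_J\big(\cos2\phi+O(\e^{-J/2})\big).
\end{equation}

Let $\zeta(\tau)$ solve \eqref{Cutoff_eq} with $\zeta(-\infty)=\zeta_\phi$. By Lemma \ref{Wave_lem}, the cutoff equals $1$ along this solution for $\tau\leqslant2J^2$, so $\Phi_\tau(\zeta(\tau))$ is an orbit of $X$ there. Letting $\tau\to-\infty$ shows that it has $\mathcal{E}=\mathcal{E}_0(\zeta_\phi)=0$. For $\tau\leqslant1$ it differs from the parabola \eqref{Parabola_eq} by $O(\e^{-J^2/4-c\tau^2})$, together with its derivatives. Hence $y$ has exactly one zero in $(-\infty,1]$. At this zero the orbit meets $\Sigma$ in a point $z_\phi$. The time of the zero and the difference $\psi(z_\phi)-\phi$ are both $O(\e^{-J^2/4})$ in $C^1$ with respect to $\phi$. In the past we have $y<0$ and $\dd s/\dd\ell\to0$, so $Q^-(z_\phi)=2$ by Proposition \ref{Data_prop}. Thus $\phi\mapsto z_\phi$ parametrizes the graph $Q=q(-\psi)$.

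Put $D(\phi)=Q^+(z_\phi)-2$. By Lemma \ref{Wave_lem}, $\zeta(-L)=\zeta_\phi+O(\e^{-cJ^4})$ in $C^1$, and the solution map of \eqref{Cutoff_eq} from $-L$ to $L$ has bounded first and second derivatives. Together with \eqref{FiniteTime_eq}, this gives $D=D_L+O(\e^{-cJ^4})$ in $C^1$. Hence \eqref{Derivative_eq} holds for $D$ as well. The two graphs meet at $\psi=0$, so $D$ has a zero at some $\phi=O(\e^{-J^2/4})$. Integrating from this zero, we get
\[D(\phi)=A_J\big(\sin2\phi+O(\e^{-J/2})\big)\quad\text{in }C^1.\]
Finally, with $\psi=\psi(z_\phi)$,
\[D(\phi)=Q^+(\psi,q(-\psi))-Q^+(\psi,q(\psi))=\big(q(-\psi)-q(\psi)\big)\big(1+O(\e^{-J^2/4})\big),\]
where the last error is bounded in $C^1$ by the $C^2$ estimate for $F$.
\end{proof}

\section{Gluing to a Geodesic}\label{Glue_sec}
Fix $J_0$ so large that the preceding results apply for $J\geqslant J_0$. Fix also $\psi_*\in\{0,\pi/2\}$ and a compact interval $\mathcal{J}\subset[J_0,\infty)$. All choices in this section are uniform for $J\in\mathcal{J}$.

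Since $q$ is $\pi$-periodic, the point $z_*=(\psi_*,q(\psi_*))$ lies on both parabolic curves. By Theorem \ref{Split_thm} they cross transversally there, so $(Q^-,Q^+)$ are local coordinates at $z_*$. Hence there are $\delta>0$ and a $C^1$ map
\[Z:[2-\delta,2+\delta]^2\to\Sigma,\qquad (Q^-,Q^+)\circ Z=\mathrm{id},\quad Z(2,2)=z_*,\]
depending continuously on $J$. We take $\delta$ so small that $\psi,\phi^-,\phi^+$ are within $1/4$ of $\psi_*$ on the image of $Z$, and that $\Theta$ is decreasing on $(2,2+\delta]$. By \eqref{Twist_eq}, as $u\to\infty$,
\begin{equation}\label{Inverse_eq}
\Theta^{-1}(u)-2\sim\beta(\Theta^{-1}(u))\sim(u/\pi)^{-2/3},\qquad \partial_u\Theta^{-1}(u)\to0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{Main_thm}]
Let $I'=\{n:n,n+1\in I\}$. We look for numbers $x_n\in[2,2+\delta]$, $n\in I'$, which will be the charges during the excursions. If $I$ has a largest element $n_+$, we prescribe $x_{n_+}\in[2-\delta,2]$. If it has a smallest element $n_-$, we prescribe $x_{n_--1}\in[2-\delta,2]$. Consider the system
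\begin{equation}\label{Fixed_eq}
x_n=\Theta^{-1}\Big(\pi m_n+\phi^-\big(Z(x_n,x_{n+1})\big)-\phi^+\big(Z(x_{n-1},x_n)\big)\Big),\qquad n\in I'.
\end{equation}
The argument of $\Theta^{-1}$ is within $1/2$ of $\pi m_n$, and $\phi^\pm\circ Z$ are Lipschitz. By \eqref{Inverse_eq}, if $m_0$ is large, the right hand side takes values in $(2,2+\delta]$ and has Lipschitz constant at most $1/2$ for the supremum norm. So \eqref{Fixed_eq} has a unique solution in $[2,2+\delta]^{I'}$, and this solution is continuous in $J$.

Choose integers $k_n$ with $k_{n+1}-k_n=m_n$, and put
\[z_n=Z(x_{n-1},x_n)+(\pi k_n,0)\in\Sigma,\qquad n\in I.\]
Then $Q^+(z_n)=Q^-(z_{n+1})=x_n$ and $\phi^-(z_{n+1})-\phi^+(z_n)=\Theta(x_n)$ for $n\in I'$. By Lemma \ref{Match_lem}, the $z_n$ are consecutive local minima of $s$ on a single orbit. The bounds on $s(\ell_n)$ and $\psi(\ell_n)$ hold by construction. The bounds on the maximum of $s$ follow from Lemma \ref{Match_lem} and \eqref{Inverse_eq}. At a finite end of $I$, Proposition \ref{Data_prop} shows that the orbit escapes monotonically, with zero limiting speed if the prescribed value is $2$ and with nonzero limiting speed otherwise. At an infinite end the lengths of the excursions are bounded below. So we have described the whole geodesic.

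Now let $I=\mathbb{Z}$. If two sequences $(m_n)$ agree for $|n|\leqslant N$, then iterating \eqref{Fixed_eq} shows that the corresponding values of $x_{-1}$ and $x_0$ differ by $O(2^{-N})$. Thus the coding map
\begin{equation}\label{Coding_eq}
(m_n)_{n\in\mathbb{Z}}\longmapsto Z(x_{-1},x_0)
\end{equation}
is continuous for the product topology. It is injective, because $m_n$ can be read off from the increments of $\psi$. Modulo $\psi\mapsto\psi+\pi$, it conjugates the shift to the first return map to $\Sigma$.

Restrict \eqref{Coding_eq} to sequences in two symbols. We obtain a compact invariant subset of $T^1\mathcal{M}/\mathrm{SO}(3)$ on which the flow is a suspension of the full shift with a continuous roof function. It therefore has positive entropy. Its preimage in the unit tangent bundle $T^1\mathcal{M}$ is compact and invariant, and has this suspension as a factor. So it has positive entropy too.
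\end{proof}

Moser's argument \cite{Moser} now shows that there is no further analytic integral near $\Sigma$, even on a single level of $H$ and $J$.

\begin{corollary}
Let $J\geqslant J_0$. A real-analytic function $G$ on $\Sigma$ which is $\pi$-periodic in $\psi$ and invariant under the first return map, where the latter is defined, is constant.
\end{corollary}
\begin{proof}
The shift on all sequences with $m_n\geqslant m_0$ has a dense orbit, so $G$ equals a constant $G_0$ on the image of \eqref{Coding_eq}. Use the coordinates $(Q^--2,Q^+-2)$. By \eqref{Inverse_eq}, this image contains points asymptotic to $(m^{-2/3},\tilde m^{-2/3})$ as $m,\tilde m\to\infty$. So it accumulates at $z_*$ along an open cone of directions. The lowest order homogeneous term of $G-G_0$ at $z_*$ would have to vanish on this cone. Hence $G=G_0$.
\end{proof}

\section{Closed Geodesics}\label{Closed_sec}
\subsection{The rotation angle}
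For $z\in\Sigma$ with $Q^+(z)\geqslant2$, let
\[\omega^+(z)=\int_0^{\tau_*(z)}\chi'\,\dd\tau,\]
with $\chi'$ given by \eqref{Chi_eq}. By Proposition \ref{Data_prop}, the integrand is $O((1+\tau^2)^{-1})$ locally uniformly in $J$, and $\tau_*\to\infty$ as $Q^+\to2$. So $\omega^+$ is continuous in $(z,J)$ on $\{Q^+\geqslant2\}$, by dominated convergence. Since $\chi'$ is invariant under $\mathcal{R}$, the corresponding increment along the incoming half of the orbit is $\omega^+(\mathcal{R}z)$. Put
\[\omega(\psi,J)=\omega^+\big(\psi,q(\psi,J)\big).\]

\begin{lemma}\label{Lagrangian_lem}
The function $\omega$ is $C^1$, and $\partial_\psi\omega=\partial_Jq$.
\end{lemma}
\begin{proof}
Consider the family of orbits starting at $(\psi,q(\psi,J))\in\Sigma$, with parameters $(\psi,J)$. In the notation of the proof of Proposition \ref{Data_prop} they have $\beta_\infty=0$. So by Lemma \ref{Wave_lem} they differ from $\Phi_\tau(\zeta(\infty))$ by $O(\e^{-c\tau^2})$ as $\tau\to\infty$, together with their first derivatives in $(\psi,J)$. The point $\zeta(\infty)$ has $Q=2$ and $\mathcal{E}_0=0$, so its model orbit is a parabola \eqref{Parabola_eq} with shifted time $\bar\tau=\tau-t(\zeta(\infty))$. Normalize $\chi$ by $\chi(\infty)=0$. Then, up to errors of the same kind,
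\[s=\frac{J^2+\bar\tau^2}{2},\quad p=\frac{\bar\tau}{s},\quad Q=2,\quad \chi=2\arctan\frac{\bar\tau}{J}-\pi.\]
In particular $\omega=-\chi(0)$ is $C^1$.

These orbits solve Hamilton's equations for $\mathcal{K}$. Hence the pullback of $\varpi$ to the $(\psi,J)$-plane at time $\tau$ does not depend on $\tau$. For the displayed expressions,
\[\dd p\wedge\dd s=\frac Js\,\dd\bar\tau\wedge\dd J,\qquad \dd Q=0,\qquad \dd J\wedge\dd\chi=\frac Js\,\dd J\wedge\dd\bar\tau,\]
so the pullback of $\varpi$ vanishes. The derivatives of the model orbits grow at most polynomially in $\tau$, so the true pullback tends to zero as $\tau\to\infty$. It is therefore zero. At $\tau=0$ we have $p=0$, $Q=q$ and $\chi=-\omega$, and the pullback equals $(\partial_Jq-\partial_\psi\omega)\,\dd J\wedge\dd\psi$.
\end{proof}

\begin{lemma}\label{Nonconstant_lem}
For at least one $\psi_*\in\{0,\pi/2\}$, the function $J\mapsto\omega(\psi_*,J)$ is not constant on $[J_0,\infty)$.
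\end{lemma}
\begin{proof}
Consider the area of a lobe between the two parabolic curves,
\[\mathcal{A}(J)=\int_0^{\pi/2}\big(q(-\psi,J)-q(\psi,J)\big)\,\dd\psi.\]
By Lemma \ref{Lagrangian_lem} and the $\pi$-periodicity of $\omega$,
\[\partial_J\mathcal{A}=2\big(\omega(0,J)-\omega(\pi/2,J)\big).\]
If both functions were constant, $\mathcal{A}$ would be affine. But by Theorem \ref{Split_thm}, $\mathcal{A}(J)\sim A_J$ is positive for large $J$ and tends to zero.
\end{proof}

\subsection{Closing the orbits}
\begin{proof}[Proof of Theorem \ref{Closed_thm}]
By Lemma \ref{Nonconstant_lem}, choose $\psi_*$ and $J_0\leqslant J_1<J_2$ such that
\[\eta:=|\omega(\psi_*,J_1)-\omega(\psi_*,J_2)|>0.\]
Apply Section \ref{Glue_sec} with this $\psi_*$ and with $\mathcal{J}=[J_1,J_2]$. Let $m\geqslant m_0$ be even, and let $(m_n)$ be an $N$-periodic sequence in $\{m,m+2\}$. By uniqueness, the solution of \eqref{Fixed_eq} is $N$-periodic for each $J\in\mathcal{J}$. After $N$ passages, $s,p,Q$ return to their initial values, $\psi$ increases by a multiple of $2\pi$, and $\chi$ increases by
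\[\alpha(J)=\sum_{n=1}^N\big(\omega^+(z_n)+\omega^+(\mathcal{R}z_n)\big).\]
The function $\alpha$ is continuous on $\mathcal{J}$.

As $m\to\infty$, the points $z_n$ and $\mathcal{R}z_n$ tend to $z_*$ modulo $\psi\mapsto\psi+\pi$, uniformly in $n$ and in the sequence. By the continuity of $\omega^+$, we can fix $m$ so large that, for all $N$ and all such sequences,
\[|\alpha(J_i)-2N\omega(\psi_*,J_i)|<N\eta/2,\qquad i=1,2.\]
Then $|\alpha(J_1)-\alpha(J_2)|>N\eta$. If $N\geqslant2\pi/\eta$, there is therefore $J\in\mathcal{J}$ with $\alpha(J)\in2\pi\mathbb{Z}$. For this $J$ all three Euler angles and all momenta return to their initial values, the angles modulo $2\pi$, and the geodesic is closed.

Since $m$ and $\mathcal{J}$ are fixed, these geodesics lie in one compact set, and their lengths are at most $CN$ with $C$ independent of $N$ and of the sequence. The image of such a geodesic in $\mathcal{M}$, taken up to rotation, determines the absolute increments of $\psi$ between consecutive minima of $s$. So it determines $(m_n)$ up to a shift and a reversal. We thus obtain at least $2^N/(2N)$ inequivalent closed geodesics of length at most $CN$ for every large $N$, which proves the theorem.
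\end{proof}

\end{document}
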